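\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{\bf Remark}
\newtheorem{Definition}[Theorem]{\bf Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Av}{\mathbb E}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[Universal lattices and spaces of nontrivial type]
{Fixed points of universal lattices on Banach spaces of nontrivial type}
\author{Claude}
\date{Autonomous unpublished manuscript}
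\keywords{Universal lattices, fixed point property, Rademacher type, Kazhdan projections}

\begin{abstract}
Let $R$ be a commutative ring generated by $d$ elements and let $n\geq 5$. We prove that an affine action of $\EL_n(R)$ on a Banach space of nontrivial type has a fixed point, and that its linear part has a Kazhdan projection, whenever the linear part grows at most like $\exp(|g|^{\alpha})$ with $\alpha<1/(d+2)$. In particular, $\SL_n(\Z[x_1,\ldots,x_d])$ has the fixed point property for all Banach spaces of nontrivial type, reflexive or not.
\end{abstract}

\maketitle

\section{Introduction}

Let $\EL_n(R)$ be the group generated by the elementary $n\times n$ matrices over a ring $R$. For $n\geq 3$ the groups $\EL_n(\Z[x_1,\ldots,x_d])=\SL_n(\Z[x_1,\ldots,x_d])$ are called universal lattices, because they map onto higher rank lattices in every characteristic. A rigidity theorem for a universal lattice holds uniformly over all these quotients. On the other hand, such a theorem has to be proved without an ambient semisimple group, and it is a basic problem to decide how much of the rigidity of lattices survives. Kazhdan's property $(T)$ does, by the work of Shalom and Vaserstein \cite{Sh}. Another proof, based on angles between root subgroups, is due to Ershov and Jaikin-Zapirain \cite{EJ}.

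We consider this problem for actions on Banach spaces. Lafforgue \cite{La1,La2} introduced strong Banach property $(T)$, which goes beyond property $(T)$ in two ways: the space is any Banach space of nontrivial type, and the representation may be unbounded, with small exponential growth. It holds for higher rank groups over non-archimedean local fields \cite{La2,Li} and for their lattices \cite{Sa1}. Yao \cite{Ya} has recently proved it for $\SL_3(\mathbb R)$. The fixed point property of real higher rank groups and their lattices for uniformly convex spaces, conjectured in \cite{BFGM}, was obtained earlier by Oppenheim \cite{Op1} and by de Laat and de la Salle \cite{LS}.

Less is known about universal lattices. Mimura \cite{Mi1} proved the fixed point property for $L^p$-spaces, $1<p<\infty$, and for spaces isomorphic to Hilbert spaces when $n\geq4$. The strongest result we know of is that of Oppenheim \cite{Op2}, which covers isometric actions on all uniformly convex spaces for $n\geq 3$. His proof first finds fixed points of root subgroups and then combines them by a convexity argument going back to \cite{Mi2}. This argument needs both an invariant norm and uniform convexity, whereas a space of nontrivial type need not even be reflexive \cite{Ja}. Our main theorem dispenses with both assumptions.

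A {\it Kazhdan projection} for a representation $\pi$ of a group $G$ is an operator $P$ in the norm closure of the convex hull of $\pi(G)$ with $\pi(g)P=P\pi(g)=P$ for all $g\in G$. We write $|g|$ for the word length with respect to a finite generating set.

\begin{Theorem}\label{thm:main}
Let $R$ be a commutative ring generated by $d$ elements, let $n\geq 5$ and $G=\EL_n(R)$. Let $\pi$ be a representation of $G$ on a Banach space $E$ of nontrivial type, and assume that
\begin{equation}\label{eq:growth}
\|\pi(g)\|\leq C\exp(|g|^{\alpha})\quad\mbox{for all }g\in G,
\end{equation}
where $C>0$ and $0<\alpha<\frac1{d+2}$. The following hold:
\begin{itemize}
\item[(i)] Every affine action of $G$ on $E$ with linear part $\pi$ has a fixed point.
\item[(ii)] $\pi$ has a Kazhdan projection.
\end{itemize}
\end{Theorem}

The theorem applies to all representations of polynomial growth. For $d\geq 1$ this case appears to be new even when $E$ is a Hilbert space. We do not reach the small exponential growth required by strong property $(T)$, and we do not treat $n=3,4$. For isometric actions, however, we obtain the exact class of spaces:

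\begin{Corollary}\label{cor:main}
Let $G$ be as in Theorem~\ref{thm:main}, with $R$ infinite, and let $E$ be a Banach space.
\begin{itemize}
\item[(a)] $E$ has nontrivial type if and only if every affine isometric action of $G$ on every Banach space finitely representable in $E$ has a fixed point.
\item[(b)] If $E$ has nontrivial type and $\mathcal S$ is a finite generating set of $G$, there is a constant $K$ such that for every finite quotient $Q$ of $G$ and every $f:Q\to E$ of mean zero
$$\sum_{x\in Q}\|f(x)\|^2\leq K\sum_{x\in Q}\sum_{s\in \mathcal S}\|f(xs)-f(x)\|^2.$$
\end{itemize}
\end{Corollary}

One implication in (a) follows from Theorem~\ref{thm:main}(i), since type is inherited by finitely representable spaces. Conversely, if $E$ has trivial type, then $\ell^1$ is finitely representable in $E$ by Pisier's theorem (see \cite{Ma}), and $G$ has no fixed point in the affine hyperplane of functions of sum $1$ in $\ell^1(G)$. For (b), apply Theorem~\ref{thm:main}(ii) to the $\ell^2$-sum $\pi$ of the right regular representations on the spaces $\ell^2(Q;E)$. It gives a finitely supported probability measure $\mu$ with $\|\pi(\mu)-P\|\leq 1/2$. Hence $\|f\|\leq 2\|f-\pi(\mu)f\|$ for $f$ of mean zero, and the triangle inequality gives (b). For example, for fixed $n\geq5$ the groups $\SL_n(F)$, with $F$ running over all finite fields, become a family of expanders with respect to every space of nontrivial type.

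The proof of Theorem~\ref{thm:main} has two parts. We first show that a product of averages over six root subgroups converges in norm. This product, and its analysis through Heisenberg subgroups, come from \cite{Op1,LS,Op2}. Our contribution to this part is a Heisenberg estimate which needs only nontrivial type and tolerates growth. The second part replaces the convexity argument by spectral theory. The limit operator commutes with $\EL_{n-2}(R)$, and a Gelfand transform argument shows that this subgroup has finite orbits on every eigenspace with nonzero eigenvalue. A second use of the same argument produces finite $G$-orbits, where the problem is finite-dimensional.
\vskip .1cm

{\bf Organization:} Notation and background are in \S~2 and \S~3. The Heisenberg estimate is proved in \S~4. In \S~5 we construct the limit operators and prove the criterion for finite orbits. Theorem~\ref{thm:main} and a uniform version of it are proved in \S~6.
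\vskip .1cm

{\bf Convention:} Representations can be pulled back and complexified, so from now on $R=\Z[x_1,\ldots,x_d]$, $G=\EL_n(R)$ with $n\geq 5$, and Banach spaces are complex.

\section{Preliminaries on elementary groups}

\subsection{Root subgroups}
We denote the elementary matrices by $e_{ij}(f)$. The matrices $e_{ij}(f)$ and $e_{kl}(g)$ commute if $j\neq k$ and $i\neq l$, and
$$e_{ij}(f)e_{jk}(g)=e_{jk}(g)e_{ij}(f)e_{ik}(fg)\quad\mbox{for distinct }i,j,k.$$
For $J\subseteq\{1,\ldots,n\}$ let $G_J$ be the subgroup generated by the $e_{ij}(R)$ with $i,j\in J$. For disjoint nonempty $I,J$ let $U_{IJ}\cong (R^{I\times J},+)$ be the subgroup generated by the $e_{ij}(R)$ with $i\in I$, $j\in J$. It is normalized by $G_I\times G_J$. In subscripts we write $i$ for $\{i\}$.

\begin{Lemma}\label{lem:facts}
Let $m\geq 3$. The following hold:
\begin{itemize}
\item[(a)] $\EL_m(R)$ is finitely generated, perfect and has property $(T)$.
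\item[(b)] If $\fa$ is an ideal of finite index in $R$, the subgroups $e_{ij}(\fa)$ generate a subgroup of finite index in $\EL_m(R)$.
\item[(c)] If $c\in\Z$ and $u$ is a monomial, then $|e_{ij}(cu)|=O(\log(2+|c|)+(\deg u)^2)$.
\end{itemize}
\end{Lemma}
\begin{proof}
For (a) see \cite{Sh} or \cite[Theorem~1.1]{EJ}. By a theorem of Tits \cite[Theorem~3]{Ni}, the subgroup in (b) contains the normal closure of the groups $e_{ij}(\fa^2)$. The corresponding quotient is an image of the Steinberg group $\operatorname{St}_m(R/\fa^2)$, and Steinberg groups of finite rings are finite for $m\geq3$ \cite[Lemma~17]{KS}. In (c), the bound for $e_{ij}(c)$ is the logarithmic distortion of unipotents in $\SL_3(\Z)$ \cite{LMR}. Splitting $u$ in half and using the commutator relation gives the quadratic bound for $e_{ij}(u)$ by induction, and one more commutator gives (c).
\end{proof}

\subsection{Heights and boxes}
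Throughout, $t$ is an integer tending to infinity and $q=2^t$. For $f=\sum_u c_uu\in R$, where $u$ runs over monomials, define the {\it height}
$$\hgt_t(f)=\max_{c_u\neq 0}\Big(\frac{\log_2|c_u|}{t^2}+\frac{\deg u}{t}\Big),\qquad \hgt_t(0)=0.$$
The height of a tuple is the largest height of an entry. A fixed element has height $o(1)$. An element of bounded height has $O(t^d)$ terms, so uniformly over such elements
\begin{align*}
\hgt_t(f+g)&\leq\max(\hgt_t(f),\hgt_t(g))+o(1),\\
\hgt_t(fg)&\leq \hgt_t(f)+\hgt_t(g)+o(1),
\end{align*}
and by Lemma~\ref{lem:facts}(c)
\begin{equation}\label{eq:length}
|e_{ij}(f)|=O(t^{d+2}).
\end{equation}

\begin{Definition}
Let $0<a\leq b$. A sequence $\mu=(\mu_t)$ of probability measures on $R^k$ has {\it range} $[a,b]$ if for all large $t$
\begin{itemize}
\item[(i)] $\mu_t$ is supported on elements of height at most $b$;
\item[(ii)] $\|\delta_f*\mu_t-\mu_t\|_1\leq 2^{-t}$ whenever $\hgt_t(f)\leq a$.
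\end{itemize}
\end{Definition}

For $c>0$ put $N=\lfloor ct\rfloor$, and let $\beta^c_t$ be the uniform measure on the box
$$\Big\{\sum_{\deg u<N}c_uu:\ 0\leq c_u<q^{N-\deg u}\Big\}.$$
We use the same symbol for the product of $k$ copies of this measure on $R^k$. If $a<c$, translation by an element of height at most $a$ moves $\beta_t^c$ by $O(t^dq^{at-N})$ in $\ell^1$. Thus $\beta^c$ has range $[a,c]$. Since $\hgt_{t+1}\leq \hgt_t\leq(1+1/t)^2\hgt_{t+1}$, the {\it shifted sequence} $(\beta^c_{t+1})_t$ has range $[a,b]$ whenever $a<c<b$.

\section{Representations of moderate growth}

A Banach space $E$ has {\it nontrivial type} if there are $p\in(1,2]$ and $C_E$ such that
$$\Big(\Av\Big\|\sum_r\eps_r\xi_r\Big\|^2\Big)^{1/2}\leq C_E\Big(\sum_r\|\xi_r\|^p\Big)^{1/p}$$
for all finite families $\xi_r\in E$, where the $\eps_r$ are independent uniform signs. This property passes to subspaces, duals, ultrapowers and the spaces $\ell^2(\Omega;E)$; see \cite{Ma}.

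\begin{Definition}
A representation of $G$ is {\it moderate} if its space has nontrivial type and it satisfies \eqref{eq:growth} for some $C$ and some $0<\alpha<1/(d+2)$.
\end{Definition}

Contragredients and ultrapowers of moderate representations are moderate. Fix a moderate representation $\pi$. By \eqref{eq:length},
\begin{equation}\label{eq:tame}
\|\pi(e_{ij}(f))\|\leq e^{o(t)}\quad\mbox{uniformly over $f$ of bounded height.}
\end{equation}
For a sequence $\mu$ of measures on $R^{I\times J}\cong U_{IJ}$, let $[\mu]_{IJ}$ be the sequence of operators $\pi(\mu_t)$. For $g\in R$, let $g\mu$ be the image of $\mu$ under multiplication by $g$. For two sequences of operators, write $A\approx B$ if $\|A_t-B_t\|=O(e^{-\gamma t})$ for some $\gamma>0$. A single operator is regarded as a constant sequence.

All our sequences of measures will be supported on elements of bounded height. By \eqref{eq:tame}, the relation $\approx$ is therefore preserved by multiplication by any $[\mu]_{IJ}$. For the same reason, if $\mu$ has range $[a,b]$ and $\nu$ is supported on elements of height at most $a$, then for every fixed $g\in R$
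\begin{equation}\label{eq:absorb}
[g\mu]_{IJ}[g\nu]_{IJ}\approx[g\mu]_{IJ}.
\end{equation}

We also need the Wiener algebra $A(\T^k)$ of functions on the torus with summable Fourier coefficients, normed by the $\ell^1$-norm of the coefficients. It contains all smooth functions. If $Z$ is a $k$-tuple of commuting invertible linear isometries, then $f\mapsto f(Z)$ is a contractive algebra homomorphism on $A(\T^k)$.

\section{Averaging in Heisenberg groups}

The geometry of the Banach space is used only through the next lemma. Let $\T_0=\{\zeta\in\T:|\zeta-1|\geq 1/2\}$. For $h\geq 1$ put
$$\mathcal K_h=\{\chi=(\chi_m)_{|m|<h}\in\T^{2h-1}:\ \chi_0\in\T_0\mbox{ and }\chi_m=1\mbox{ for }m<0\}.$$
For $\sigma,\tau\in\{0,1\}^h$ let $w_{\sigma\tau}$ be the character $\chi\mapsto\prod_{r,s}\chi_{r-s}^{\sigma_r\tau_s}$ of $\T^{2h-1}$.

\begin{Lemma}\label{lem:scalar}
Let $E$ have nontrivial type. There are $h$ and $\eps\in(0,1)$ such that for all $\chi\in\mathcal K_h$ and all vectors $\xi_\sigma$ in the unit ball of $E$
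$$\Av_\tau\big\|\Av_\sigma\, w_{\sigma\tau}(\chi)\xi_\sigma\big\|\leq 1-\eps,$$
where both averages are taken over $\{0,1\}^h$.
\end{Lemma}
\begin{proof}
Choose $h$ with $2C_Eh^{1/p}<h/8$ and put $\eps=4^{-h}/128$. If the inequality fails, there are functionals $\eta_\tau$ of norm $1$ such that the $4^h$ numbers $w_{\sigma\tau}(\chi)\eta_\tau(\xi_\sigma)$ have average real part greater than $1-\eps$. These numbers lie in the unit disc, so each has real part at least $1-1/128$ and hence is within $1/8$ of $1$.

Let $\sigma$ be the $r$-th standard basis vector, and write $\xi_r$ for $\xi_\sigma$. Then $w_{\sigma\tau}(\chi)=\chi_0^{\tau_r}m_r(\tau)$, where $m_r(\tau)=\prod_{s<r}\chi_{r-s}^{\tau_s}$. Thus $\eta_\tau(m_r(\tau)\xi_r)$ is within $1/8$ of $\chi_0^{-\tau_r}$. The number $\Av_\tau(-1)^{\tau_r}\chi_0^{-\tau_r}=(1-\chi_0^{-1})/2$ does not depend on $r$ and has modulus at least $1/4$. Therefore
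$$\Av_\tau\Big\|\sum_{r=1}^h(-1)^{\tau_r}m_r(\tau)\xi_r\Big\|\geq \frac h4-\frac h8=\frac h8.$$

On the other hand, $m_r$ depends only on $\tau_1,\ldots,\tau_{r-1}$. Write $\operatorname{Re}m_r$ as the average of a sign $\eps_r'$, which is a function of $\tau_1,\ldots,\tau_{r-1}$ and of an independent auxiliary variable, over that variable. For each value of the auxiliary variable the products $(-1)^{\tau_r}\eps'_r$ are independent uniform signs. By Jensen's inequality, the real parts of the $m_r$ contribute at most $C_Eh^{1/p}$ to the left-hand side. The same holds for the imaginary parts, which contradicts the choice of $h$.
\end{proof}

We next iterate this gain and allow the center to act by operators. The triangular rearrangement in the proof follows \cite{Op1,LS}. The center has to be decomposed only once, because every block sees the same central elements. This is in the spirit of Lafforgue's use of the fast Fourier transform \cite{La2}.

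\begin{Theorem}\label{thm:toeplitz}
Let $E$ have nontrivial type. There are $C$ and $\theta<1$ with the following property. Let $X_1,\ldots,X_\ell$, $Y_1,\ldots,Y_\ell$ and $Z_m$, $|m|<\ell$, be invertible linear isometries of $E$. Assume that the $X_r$ commute, the $Y_s$ commute, each $Z_m$ commutes with all these operators, and $X_rY_s=Y_sX_rZ_{r-s}$. Let $\xi\in E$ and $\delta\geq0$ satisfy
\begin{itemize}
\item[(i)] $\|Z_m\xi-\xi\|\leq\delta$ for all $m<0$;
\item[(ii)] $\omega(Z_0)\xi=0$ for every smooth function $\omega$ on $\T$ vanishing on $\T_0$.
\end{itemize}
Then
$$\Big\|\prod_{r=1}^\ell\frac{1+X_r}2\prod_{s=1}^\ell\frac{1+Y_s}2\,\xi\Big\|\leq C(\theta^\ell\|\xi\|+\ell^2\delta).$$
\end{Theorem}
\begin{proof}
Take $h$ and $\eps$ from Lemma~\ref{lem:scalar}. We may assume that $\ell=Nh$ with $N\geq 1$, since surplus factors with $X_r$ can be discarded and those with $Y_s$ can be absorbed in $\xi$. Divide the indices into $N$ consecutive blocks of length $h$, and put
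$$B_k=\prod_{r}\frac{1+X_r}2\prod_{s}\frac{1+Y_s}2,\quad\mbox{with $r,s$ in the $k$-th block.}$$
To pass from the product in the statement to $B_N\cdots B_1$, one interchanges $X_r$ and $Y_s$ only for $r<s$. Each term in the expansion of the product changes by at most $\ell^2$ factors $Z_m$ with $m<0$. By (i), the error on $\xi$ is at most $\ell^2\delta$. So it suffices to estimate $B_N\cdots B_1\xi$.

Let $Z=(Z_m)_{|m|<h}$ and fix $\chi\in\mathcal K_h$. Take two small cubes $V\subset V'$ in $\T^{2h-1}$ centered at the identity, with $V'$ slightly larger than $V$, and put $g_\chi=|V|^{-1}1_V*1_{\chi V'}$. Then $g_\chi=1$ near $\chi$. For a character $w$ we have $wg_\chi=|V|^{-1}(w1_V)*(w1_{\chi V'})$. The Plancherel theorem and the Cauchy--Schwarz inequality therefore give
$$\|g_\chi\|_A\leq \sqrt{|V'|/|V|},\qquad \|(w-w(\chi))g_\chi\|_A\leq 2\sqrt{|V'|/|V|}\,\sup_{V'}|w-1|.$$
Choose the cubes so that the first norm is at most $1+\eps/4$ and the second is at most $\eps/4$ for every $w=w_{\sigma\tau}$. In multi-index notation for the $k$-th block, $B_k=\Av_\tau\Av_\sigma Y^\tau X^\sigma w_{\sigma\tau}(Z)$. If $w_{\sigma\tau}(Z)$ is replaced by the scalar $w_{\sigma\tau}(\chi)$, this operator has norm at most $1-\eps$ by Lemma~\ref{lem:scalar}. Hence for every $k$
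\begin{equation}\label{eq:block}
\|B_kg_\chi(Z)\|\leq(1-\eps)(1+\eps/4)+\eps/4\leq 1-\eps/2.
\end{equation}

Since $\mathcal K_h$ is compact, there are smooth functions $f_1,\ldots,f_M$ whose sum is $1$ near $\mathcal K_h$ and such that each $f_i$ satisfies $f_ig_\chi=f_i$ for some $\chi\in\mathcal K_h$. They depend only on $E$. Writing $f_i=g_\chi^Nf_i$, we get from \eqref{eq:block}
$$\|B_N\cdots B_1f_i(Z)\|\leq(1-\eps/2)^N\|f_i\|_A.$$

It remains to bound $f_0(Z)\xi$, where $f_0=1-\sum_{i\geq 1} f_i$. Fix a smooth real function $\omega$ on $\T$ with zero set $\T_0$. The common zero set of $\omega(\chi_0)$ and the functions $\chi_m-1$, $m<0$, is $\mathcal K_h$, and $f_0$ vanishes near it. Dividing $f_0$ by $\omega(\chi_0)^2+\sum_{m<0}|\chi_m-1|^2$, we find smooth functions $a_m$ with
$$f_0=a_0\,\omega(\chi_0)+\sum_{m<0}a_m\cdot(\chi_m-1).$$
By (i) and (ii), $\|f_0(Z)\xi\|\leq\delta\sum_{m<0}\|a_m\|_A$. The $B_k$ are contractions, so the theorem follows.
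\end{proof}

Let $H$ be the group of upper unitriangular $3\times 3$ matrices over $R$.

\begin{Proposition}\label{prop:heis}
Let $a,b>0$ and $0<c<c'<a+b$, and put
$$F_t=e_{12}(\beta_t^a)\,\big(e_{13}(\beta^c_t)-e_{13}(\beta_t^{c'})\big)\,e_{23}(\beta_t^b)\in\C[H].$$
If $\rho$ is an isometric representation of $H$ on a space of nontrivial type, then $\|\rho(F_t)\|$ decays exponentially in $t$.
\end{Proposition}
\begin{proof}
Write $X,Y,Z$ for $\rho\circ e_{12},\rho\circ e_{23},\rho\circ e_{13}$. Put $x_0=q$. For a monomial $y$ in $x_0,\ldots,x_d$, let $\wt(y)$ be its total degree. Call $2^iy\in R$, where $0\leq i<t$, a {\it digit} of weight $\wt(y)$. Then $\beta^a_t$ is the convolution of the measures $(\delta_0+\delta_f)/2$ over all digits $f$ of weight less than $A=\lfloor at\rfloor$, and similarly for the other boxes. Put $B=\lfloor bt\rfloor$.

Pass from $\beta^c_t$ to $\beta^{c'}_t$ by adding digits in order of increasing weight. This writes $\rho(F_t)$ as a sum of polynomially many terms
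$$\tfrac12X(\beta^a_t)\,(1-Z(f))Z(\lambda)\,Y(\beta^b_t).$$
Here $f=2^iy$ is a digit of some weight $N$ with $\lfloor ct\rfloor\leq N<c't$, and $\lambda$ is a convolution over a set of digits which includes all digits of weight less than $N$. We estimate these terms uniformly.

Fix a smooth function $\varphi$ on $\mathbb R$ which is supported in $[-\frac14,\frac14]$ and equals $1$ on $[-\frac18,\frac18]$. Put $\varphi_k(e^{2\pi\mathrm{i}s})=\varphi(2^ks)$ for $|s|\leq\frac12$. The Fourier coefficients of $\varphi_k$ are $2^{-k}\widehat\varphi(2^{-k}m)$, $m\in\Z$. Hence $\|\varphi_k\|_A=O(1)$ and $\|(1-\zeta)\varphi_t(\zeta)\|_A=O(2^{-t})$. We have $1=\varphi_t+\sum_{k=0}^t\psi_k$, where $\psi_0=1-\varphi_0$ and $\psi_k=\varphi_{k-1}-\varphi_k$ for $k\geq1$. So it is enough to prove exponential decay, uniformly in $0\leq k\leq t$, of
\begin{equation}\label{eq:piece}
X(\beta^a_t)\,\psi_k(Z(f))Z(\lambda)\,Y(\beta^b_t).
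\end{equation}
On the support of $\psi_k$ we have $\frac18\leq 2^k|s|\leq\frac12$, and therefore $\zeta^{2^k}\in\T_0$.

Let $\ell=\lfloor\gamma t\rfloor$, where $\gamma=\gamma(a,b,c,c',d)>0$ is so small that for large $t$
$$3\ell\leq \frac N{d+1},\qquad 3\ell+2\leq\min(A,B),\qquad N+3\ell+3\leq A+B.$$
Some $x\in\{x_0,\ldots,x_d\}$ occurs in $y$ with exponent at least $3\ell$. Thus $y=y_1y_2x^{3\ell}$ with $\wt(y_1)\leq A-3\ell-2$ and $\wt(y_2)\leq B-3\ell-1$. For $1\leq r,s\leq \ell$ put
$$u_r=2^{i+k}y_1x^{3r},\qquad v_s=y_2x^{3(\ell-s)}.$$
Since $i+k<2t$, the $u_r$ are distinct digits of weight less than $A$. The $v_s$ are distinct digits of weight less than $B$. The product $u_rv_s$ depends only on $r-s$. Denote it by $f_{r-s}$, so that $f_0=2^kf$. For $m<0$ we have $f_m=c_uu$, where $u$ is a monomial in $x_1,\ldots,x_d$ and $0<c_u<q^{N-\deg u-1}$. Hence $\|\delta_{f_m}*\lambda-\lambda\|_1\leq 2/q$.

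Put $X_r=X(u_r)$, $Y_s=Y(v_s)$ and $Z_m=Z(f_m)$. Then \eqref{eq:piece} equals
$$X'\prod_r\frac{1+X_r}2\prod_s\frac{1+Y_s}2\;\psi_k(Z(f))Z(\lambda)Y'$$
with contractions $X',Y'$. The image of a unit vector under $\psi_k(Z(f))Z(\lambda)Y'$ has bounded norm. It satisfies (i) of Theorem~\ref{thm:toeplitz} with $\delta=O(1/q)$. It satisfies (ii) because $\omega(\zeta^{2^k})\psi_k(\zeta)=0$ whenever $\omega$ vanishes on $\T_0$. So \eqref{eq:piece} has norm $O(\theta^\ell+\ell^2/q)$.
\end{proof}

We now return to a moderate representation $\pi$ of $G$ on $E$.

\begin{Corollary}\label{cor:sandwich}
Let $I,J,K$ be disjoint nonempty sets of indices and $g\in R$. Suppose that $\mu$ has range $[a,a']$, $\nu$ has range $[b,b']$, and $\lambda,\lambda'$ have range $[c,c']$ with $c'<a+b$. Then
$$[\mu]_{IJ}[g\lambda]_{IK}[\nu]_{JK}\approx[\mu]_{IJ}[g\lambda']_{IK}[\nu]_{JK}.$$
The same holds with the two outer factors interchanged on both sides.
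\end{Corollary}
\begin{proof}
Choose $a_1\in(0,a)$ and $c_1>c'$ with $c_1<a_1+b$. By \eqref{eq:absorb}, $[g\lambda]\approx[g\lambda][g\beta^c]$ and $[g\lambda][g\beta^{c_1}]\approx[g\beta^{c_1}]$, and likewise for $\lambda'$. As $U_{IK}$ commutes with $U_{IJ}$ and $U_{JK}$, it suffices to treat $\lambda=\beta^c$, $\lambda'=\beta^{c_1}$, and to change one entry $(i,k)$ at a time. Fix $j\in J$. By \eqref{eq:absorb} again, $[\mu]_{IJ}\approx[\mu]_{IJ}[\pm g\beta^{a_1}]_{ij}$ and $[\nu]_{JK}\approx[\beta^b]_{jk}[\nu]_{JK}$. So we only need to show that $\pi(\phi(F_t))\approx0$ for $F_t$ as in Proposition~\ref{prop:heis}, where $\phi:H\to G$ is the homomorphism
$$e_{12}(f)\mapsto e_{ij}(gf),\qquad e_{23}(f)\mapsto e_{jk}(f),\qquad e_{13}(f)\mapsto e_{ik}(gf).$$
For the interchanged order, send $e_{12}(f)$ to $e_{jk}(f)$ and $e_{23}(f)$ to $e_{ij}(-gf)$ instead.

We use the transference method \cite{CW}. Let $D$ be a large constant and $N=2^{Dt^2}$. Let $\Omega_t$ be the set of all $e_{13}(w)e_{23}(v)e_{12}(u)$ in which $u,v$ have degree at most $Dt$ and coefficients of modulus at most $N$, while $w$ has degree at most $2Dt$ and coefficients of modulus at most $N^3$. Define $\Omega'_t$ in the same way with the coefficient bounds $N+\sqrt N$ and $N^3+N^2$. For large $t$ we have $|\Omega'_t|\leq 4|\Omega_t|$, and $s^{-1}\Omega_t\subseteq\Omega_t'$ for all $s$ in the support of $F_t$. Put $\sigma=\pi\circ\phi$. By \eqref{eq:tame}, $W_t=\max_{y\in\Omega'_t}\|\sigma(y^{\pm1})\|\leq e^{o(t)}$.

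Let $\rho$ be the left regular representation on $\ell^2(H;E)$. For $\xi\in E$, let $\Xi(y)=\sigma(y^{-1})\xi$ on $\Omega'_t$ and $\Xi=0$ elsewhere. Then $(\rho(F_t)\Xi)(y)=\sigma(y^{-1})\sigma(F_t)\xi$ for $y\in\Omega_t$. Comparing norms gives $\|\sigma(F_t)\|\leq 2W_t^2\|\rho(F_t)\|$, and Proposition~\ref{prop:heis} finishes the proof.
\end{proof}

\section{Limits of averages and finite orbits}

In this section $\pi$ is a moderate representation of $G$ on $E$.

\subsection{Two limit constructions}
The moves in the first construction are those of \cite{Op1,LS}, applied to blocks of indices.

\begin{Proposition}\label{prop:hexagon}
Let $I,J,K$ be disjoint nonempty sets of indices. There is an operator $T(I,J,K)$ such that
$$[\mu_1]_{IJ}[\mu_2]_{IK}[\mu_3]_{JK}[\mu_4]_{JI}[\mu_5]_{KI}[\mu_6]_{KJ}\approx T(I,J,K)$$
for all $\mu_1,\ldots,\mu_6$ with range $[0.9,1.1]$. It commutes with $\pi(G_I)$.
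\end{Proposition}
\begin{proof}
Each of the four inner factors forms, with its two neighbors, a triple as in Corollary~\ref{cor:sandwich}. So, up to $\approx$, we may replace $\mu_2,\mu_5$ by $\beta^{1.7}$ and then $\mu_3,\mu_4$ by $\beta^{0.5}$. The commutators of elements in the supports of the first and third factors now have height at most $1.6+o(1)$, and are absorbed by the second factor. Hence the first and third factors can be interchanged, and so can the fourth and sixth. We arrive at
$$[\beta^{0.5}]_{JK}[\beta^{1.7}]_{IK}[\mu_1]_{IJ}[\mu_6]_{KJ}[\beta^{1.7}]_{KI}[\beta^{0.5}]_{JI}.$$
Here Corollary~\ref{cor:sandwich} lets us replace $\mu_1$ and $\mu_6$ by $\beta^1$. Thus all the products in the statement are equivalent. Comparing $\beta^1$ with its shifted sequence, we see that they converge exponentially fast to a common limit. Conjugation by a fixed element of $G_I$ changes heights by $o(1)$, so it takes $\beta^1$ to a sequence with range $[0.9,1.1]$. This gives the last assertion.
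\end{proof}

\begin{Proposition}\label{prop:column}
Let $D,J$ be disjoint nonempty sets of indices with $|D|\geq 2$, and let $V$ be the space of $G_D$-fixed vectors. There are operators $p_J,p^J:V\to V$, commuting with $G_J$, such that
$$[\mu]_{DJ}|_V\approx p_J\quad\mbox{and}\quad[\mu]_{JD}|_V\approx p^J$$
for every sequence $\mu$ which has a range. If $J=J_1\sqcup J_2$, then $p_J=p_{J_1}p_{J_2}$ and $p^J=p^{J_1}p^{J_2}$.
\end{Proposition}
\begin{proof}
We first claim that $[\beta^a]_{DJ}|_V\approx[\beta^b]_{DJ}|_V$ for all $0<a<b$. Change one entry $(i,k)$ at a time, and pick $j\in D\setminus\{i\}$. Since $U_{DJ}$ is abelian, we can move the factors for $(j,k)$ and $(i,k)$ to the right end. Then we can append $[\beta^{b+1}]_{ij}$, which is the identity on $V$. Now Corollary~\ref{cor:sandwich} applies, and the claim follows. If $\mu$ has range $[a,b]$, then by \eqref{eq:absorb}, on $V$,
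$$[\mu]\approx[\mu][\beta^a]\approx[\mu][\beta^{b+1}]\approx[\beta^{b+1}].$$
So all these sequences are equivalent, and as before they converge exponentially fast to an operator $p_J:V\to E$. The group $G_D\times G_J$ preserves $V$, and conjugation by its elements preserves the property of having a range. Hence $p_J$ commutes with $G_D\times G_J$, and in particular takes values in $V$. The product formula follows by passing to the limit. The argument for $p^J$ is symmetric.
\end{proof}

\subsection{Regularizing operators}
Put $\beta^*=\beta^{0.04}$.

\begin{Definition}
Let $V\subseteq E$ be a closed $G_J$-invariant subspace. A bounded operator $S$ on $V$ is {\it regularizing for $G_J$} if it commutes with $G_J$ and the sequence $S[g\beta^*]_{ik}$ converges in operator norm on $V$ for all $g\in R$ and all distinct $i,k\in J$.
\end{Definition}

\begin{Lemma}\label{lem:reg}
The following hold:
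\begin{itemize}
\item[(a)] Let $B=\{3,\ldots,n\}$. Then $T=T(B,\{1\},\{2\})$ is regularizing for $G_B$ on $E$.
\item[(b)] In the setting of Proposition~\ref{prop:column}, $p_Jp^J$ is regularizing for $G_J$ on $V$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\lambda$ be either $\beta^*$ or its shifted sequence. In both cases it suffices to show that, up to $\approx$, the product of the given operator with $[g\lambda]_{ik}$ does not depend on this choice.

(a) Put $T^+=[\beta^1]_{B1}[\beta^1]_{B2}[\beta^1]_{12}$ and $T^-=[\beta^1]_{1B}[\beta^1]_{2B}[\beta^1]_{21}$. Let $y_t\in U_{ik}$ have height at most $0.05$. Conjugation by $y_t$ takes the three measures in $T^-$ to sequences with range $[0.9,1.1]$. So $T\pi(y_t)\approx T^+\pi(y_t)T^-$ by Proposition~\ref{prop:hexagon}. Choosing for each $t$ the element $y_t$ with the largest error shows that this estimate is uniform. We may therefore average over $g\lambda$. Since $U_{12}$ commutes with $U_{ik}$ and $U_{1B}$, we get
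$$T[g\lambda]_{ik}\approx[\beta^1]_{B2}\Big([\beta^1]_{B1}[g\lambda]_{ik}[\beta^1]_{1B}\Big)[\beta^1]_{12}[\beta^1]_{2B}[\beta^1]_{21}.$$
The factors $[\beta^1]_{i1}$ and $[\beta^1]_{1k}$ can be placed next to $[g\lambda]_{ik}$, and Corollary~\ref{cor:sandwich} applies.

(b) On $V$ we have $p_Jp^J[g\lambda]_{ik}=p_J[g\lambda]_{ik}p^J\approx[\beta^1]_{DJ}[g\lambda]_{ik}[\beta^1]_{JD}$. Apply Corollary~\ref{cor:sandwich} to the entries $(j,k),(i,k),(i,j)$ for any $j\in D$.
\end{proof}

\begin{Theorem}\label{thm:finite}
Let $|J|\geq 3$ and let $S$ be regularizing for $G_J$ on $V$. Suppose that $\xi\in V$ satisfies $\xi=SA\xi$ for some bounded operator $A$ on $V$ which commutes with $S$. Then there is an ideal $\fa$ of finite index in $R$ such that $\xi$ is fixed by $e_{ik}(\fa)$ for all distinct $i,k\in J$.
\end{Theorem}
\begin{proof}
Assume that $\xi\neq0$ and put $\kappa=1/(1+\|A\|)$. Let $W$ be the Banach space of bounded sequences $(\xi_m)_{m\geq0}$ in $V$ with $S\xi_{m+1}=\kappa\xi_m$ for all $m$. It contains the sequence $\xi_m=\kappa^mA^m\xi$, and $G_J$ acts on it coordinatewise. Fix distinct $i,j,k\in J$. It is enough to find an ideal $\fa$ of finite index such that $e_{ik}(\fa)$ acts trivially on $W$.

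Since $\xi_m=\kappa^{-1}S\xi_{m+1}$, for each $g\in R$ the averages $[g\beta^*]_{ik}$ converge in norm on $W$. Their limit $Q_g$ is the identity on the $e_{ik}(gR)$-fixed vectors, and by \eqref{eq:absorb} its image consists of such vectors. Thus $Q_g$ is an idempotent.

Let $\mathcal A$ be the commutative Banach algebra of operators on $W$ generated by $U_{ik}U_{jk}\cong R^2$. Group elements have spectral radius at most $1$ by \eqref{eq:growth}, so every character of $\mathcal A$ restricts to a unitary character of $R^2$. This identifies the spectrum of $\mathcal A$ with a compact set $\Sigma\subseteq\widehat R\times\widehat R$. We write the Pontryagin dual $\widehat R$ additively, as an $R$-module with $(r\chi)(s)=\chi(rs)$. The set $\Sigma$ has two properties.
\begin{itemize}
\item[(1)] If $(\chi,\chi')\in\Sigma$ and $r\in R$, then $(\chi+r\chi',\chi')$ and $(\chi,\chi'+r\chi)$ lie in $\Sigma$. Indeed, $U_{ji}$ and $U_{ij}$ act on $\mathcal A$ by conjugation.
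\item[(2)] For each $g\in R$, the subsets $\{g\chi=0\}$ and $\{g\chi'=0\}$ of $\Sigma$ are open. Indeed, the indicator of the first is the Gelfand transform of $Q_g\in\mathcal A$, and the second is treated in the same way.
\end{itemize}

We claim that the annihilator $\mathfrak b$ of any $(\chi,\chi')\in\Sigma$ has finite index. Suppose not. Then some minimal prime $\fp$ over $\mathfrak b$ has infinite index. As $R$ is Noetherian, $\fp$ is an associated prime of $R/\mathfrak b$, so it is the annihilator of $(g\chi,g\chi')$ for some $g\in R$. A prime which is the intersection of two ideals equals one of them. By symmetry we may assume that $\fp$ is the annihilator of $g\chi'$. The subgroup $Rg\chi'$ of $\widehat{R/\fp}$ then separates the points of $R/\fp$, so it is dense. The infinite compact group $\widehat{R/\fp}$ contains $g\chi$ and has no isolated points. Hence there are $r_m\in R$ such that the elements $g(\chi+r_m\chi')$ are nonzero and tend to $0$. By (1), the points $(\chi+r_m\chi',\chi')$ lie in $\Sigma$. They lie outside $\{g\chi=0\}$ but have a limit point in this set, contrary to (2). This proves the claim.

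For an ideal $\fa=(g_1,\ldots,g_s)$, the set $\Sigma_\fa=\{\fa\chi=0\}$ is open in $\Sigma$ by (2). By the claim, these sets cover $\Sigma$ as $\fa$ runs over the ideals of finite index. Taking a finite subcover and intersecting the ideals, we obtain a single $\fa$ of finite index with $\Sigma_\fa=\Sigma$. The idempotent $Q_{g_1}\cdots Q_{g_s}$ then has Gelfand transform $1$. So it is invertible, and hence equal to the identity. This means that $e_{ik}(\fa)$ acts trivially on $W$.
\end{proof}

\section{Proof of the main theorem and a variation}

Let $B=\{3,\ldots,n\}$ and $L=G_B\cong \EL_{n-2}(R)$. Let $\nu$ be the step distribution of a lazy simple random walk on $L$. By property $(T)$ there is $\theta_0<1$ such that $\nu$ has norm at most $\theta_0$ in every unitary representation of $L$ without nonzero fixed vectors. In any moderate representation $\pi$ we put
$$T=T(B,\{1\},\{2\}),\qquad \Theta_M=T\,\pi(\nu)^M.$$
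These operators lie in the closed convex hull of $\pi(G)$. They are limits of sequences in $\C[G]$ which do not depend on $\pi$, so they are compatible with bounded equivariant maps and with ultrapowers. The main theorem is a consequence of the following description of their eigenvectors.

\begin{Theorem}\label{thm:eigen}
Let $\pi$ be a moderate representation, and choose $M$ with $\|T\|\theta_0^M<1$. If $\Theta_M\xi=z\xi$ with $|z|\geq 1$, then $\xi$ is fixed by $G$.
\end{Theorem}

We begin with the deduction of Theorem~\ref{thm:main}. It is a version of the ultraproduct argument which relates Kazhdan projections to affine actions (compare \cite{Sa2}).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal Z$ be the Banach space of cocycles $b:G\to E$, normed by $\max_{s\in\mathcal S}\|b(s)\|$ for a finite generating set $\mathcal S$. It is a closed subspace of $E^{\mathcal S}$. For $\xi\in E$, let $\partial\xi$ be the cocycle $g\mapsto\pi(g)\xi-\xi$. Let $G$ act on $\widetilde E=E\oplus\mathcal Z$ by
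$$g(\xi,b)=(\pi(g)\xi+b(g),\,b).$$
Since $\|b(g)\|=O(|g|\exp(|g|^\alpha))\|b\|$, this representation is moderate, with a slightly larger $\alpha$. The surjection $\Pi:\widetilde E\to\mathcal Z$, $\Pi(\xi,b)=b+\partial\xi$, has kernel $\widetilde E^G$. It therefore induces a moderate representation on $\mathcal Z$, given by $g\cdot b=b+\partial(b(g))$. Choose $M$ as in Theorem~\ref{thm:eigen} for $\mathcal Z$, and write $\Theta=\Theta_M$.

We claim that $\Theta$ has spectral radius less than $1$ on $\mathcal Z$. Otherwise some boundary point $z$ of its spectrum has $|z|\geq1$, and there are unit vectors $b_m\in\mathcal Z$ with $\|\Theta b_m-zb_m\|\to0$. They define an eigenvector in an ultrapower of $\mathcal Z$, which is $G$-fixed by Theorem~\ref{thm:eigen}. So for each $g$, $\partial(b_m(g))\to0$ along the ultrafilter. Hence the cocycle $g\mapsto(b_m(g))_m$ takes values in the fixed vectors of the ultrapower of $E$, and is thus a homomorphism. It is nonzero on some element of $\mathcal S$, which is impossible because $G$ is perfect. This proves the claim.

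On $\widetilde E$ the operator $\Theta-1$ vanishes on $\ker\Pi$, so $\|(\Theta-1)\eta\|=O(\|\Pi\eta\|)$. By the claim, $\|\Theta^{m+1}-\Theta^m\|$ decays exponentially. Thus $\Theta^m$ converges in norm to an operator $\widetilde P$ with image in $\widetilde E^G$. Like every operator in the closed convex hull of the group, $\widetilde P$ preserves the second coordinate. So $\widetilde P(0,b)=(\xi,b)$, where $\pi(g)\xi+b(g)=\xi$ for all $g$. This proves (i).

The restriction $P$ of $\widetilde P$ to $E$ lies in the closed convex hull of $\pi(G)$ and satisfies $\pi(g)P=P$. Applying this to the contragredient representation, we find $P'$ in the same convex hull with $P'\pi(g)=P'$. Then $P=P'P=P'$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
{\it Step 1: $\xi$ is fixed by $L$.} We have $\xi=TA\xi$, where $A=z^{-1}\pi(\nu)^M$ commutes with $T$. By Lemma~\ref{lem:reg}(a), Theorem~\ref{thm:finite} and Lemma~\ref{lem:facts}(b), the $L$-orbit of $\xi$ is finite. Let $\xi_0$ be the average of this orbit and $\xi_1=\xi-\xi_0$. The orbit of $\pi(\nu)^M\xi$ also has average $\xi_0$. Since $T$ commutes with $L$, it follows that $\Theta_M\xi_0=T\xi_0=z\xi_0$, and hence $\Theta_M\xi_1=z\xi_1$. The span of $L\xi_1$ is a finite-dimensional representation of a finite quotient of $L$ without nonzero fixed vectors. Therefore
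$$\|\xi_1\|\leq\|z^m\xi_1\|=\|T^m\pi(\nu)^{Mm}\xi_1\|=O\big((\|T\|\theta_0^M)^m\big),$$
and $\xi_1=0$. In particular, $T\xi=z\xi$.
\vskip .1cm

{\it Step 2: the $G$-orbit of $\xi$ is finite.} Put
$$I=\{1,2\},\qquad J=\{1,2,3\},\qquad D=\{4,\ldots,n\}.$$
Let $V$ be the space of $G_D$-fixed vectors and $\Gamma=T(\{3\},\{1\},\{2\})$. The operator $\Gamma$ is a limit of averages over $G_J$. So it preserves $V$ and commutes with $S=p_Jp^J$.

Abbreviate $[\beta^1]_{KK'}$ to $m_{KK'}$. The groups $U_{BI}$ and $U_{IB}$ are abelian and $B=\{3\}\sqcup D$, so
$$T\approx m_{DI}\,(m_{31}m_{32}m_{12}m_{13}m_{23})\,m_{ID}\,m_{21}.$$
Restrict this to $V$, which is preserved by $G_J$. By Proposition~\ref{prop:column} we can replace $m_{ID}$ by $p^I$, which commutes with $m_{21}$, and then replace $m_{DI}$ by $p_I$. The six remaining factors converge to $\Gamma$. Hence $T|_V=p_I\Gamma p^I$.

The vectors $\xi$ and $T\xi$ are fixed by $U_{3D}$ and $U_{D3}$, which are subgroups of $L$. Therefore
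$$z\xi=T\xi=p_{\{3\}}p_I\,\Gamma\, p^Ip^{\{3\}}\xi=p_J\Gamma p^J\xi=S\Gamma\xi.$$
By Lemma~\ref{lem:reg}(b) and Theorem~\ref{thm:finite}, with $A=z^{-1}\Gamma$, there is an ideal $\fa$ of finite index such that $\xi$ is fixed by $e_{ik}(\fa)$ for $i,k\in J$. The stabilizer of $\xi$ also contains $L$. Conjugating by signed permutation matrices in $L$, we see that it contains $e_{ik}(\fa)$ for all $i\neq k$. So it has finite index by Lemma~\ref{lem:facts}(b).
\vskip .1cm

{\it Step 3: $\xi$ is fixed by $G$.} The span of $G\xi$ is finite-dimensional and has an invariant inner product. On this space the averages $m_{KK'}$ converge to the orthogonal projection onto the $U_{KK'}$-fixed vectors. Thus $T$ is a product of six orthogonal projections. Since $T\xi=z\xi$ with $|z|\geq 1$, each of them fixes $\xi$. In particular, $\xi$ is fixed by $U_{BI}$ and $U_{IB}$, and these subgroups generate $G$.
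\end{proof}

\subsection{A uniform version}
Strong property $(T)$ is usually stated for a whole class of representations at once. Theorem~\ref{thm:main}(ii) can be put in this form.

\begin{Theorem}
Fix $p\in(1,2]$, constants $C_0,C$ and $0<\alpha<1/(d+2)$. Consider all representations of $G$ which satisfy \eqref{eq:growth} and act on spaces of type $p$ with constant at most $C_0$. There are finitely supported probability measures $\mu_m$ on $G$ such that $\pi(\mu_m)$ converges in norm to the Kazhdan projection of $\pi$, uniformly over these representations.
\end{Theorem}
\begin{proof}
For $f\in\C[G]$ let $\|f\|_*$ be the supremum of $\|\pi(f)\|$ over the class. Choose countably many representations in the class which realize this supremum for all $f$ with coefficients in $\mathbb Q(\mathrm i)$. Their $\ell^2$-sum $\pi_0$ is moderate, and $\|\pi_0(f)\|=\|f\|_*$ for all $f$. Take $\mu_m$ such that $\pi_0(\mu_m)$ converges to the Kazhdan projection of $\pi_0$. Then $(\mu_m)$ is Cauchy for $\|\cdot\|_*$, and $\|g\mu_m-\mu_m\|_*$ and $\|\mu_mg-\mu_m\|_*$ tend to $0$ for each $g\in G$.
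\end{proof}

\begin{Remark}
(a) Some bound on growth is necessary when $d\geq1$. Let $G$ act on the complex $n\times n$ matrices by conjugation, after evaluation at the origin. Then $g\mapsto\big(\frac{\partial g}{\partial x_1}g^{-1}\big)(0)$ is a cocycle, and in the resulting affine action $e_{12}(x_1)$ is a nonzero translation. The linear part of this action grows exponentially.

(b) The exponent $1/(d+2)$ comes from comparing the gain $e^{-\gamma t}$ in Proposition~\ref{prop:heis} with the word length in \eqref{eq:length}. We do not know whether universal lattices have strong property $(T)$.
\end{Remark}

\begin{thebibliography}{BFGM}

\bibitem[BFGM]{BFGM} Uri Bader, Alex Furman, Tsachik Gelander and Nicolas Monod,
{\it Property $(T)$ and rigidity for actions on Banach spaces},
Acta Math. 198 (2007), 57--105.

\bibitem[CW]{CW} Ronald Coifman and Guido Weiss,
{\it Transference methods in analysis},
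CBMS Regional Conf. Ser. in Math. 31, Amer. Math. Soc., 1977.

\bibitem[EJ]{EJ} Mikhail Ershov and Andrei Jaikin-Zapirain,
{\it Property $(T)$ for noncommutative universal lattices},
Invent. Math. 179 (2010), 303--347.

\bibitem[Ja]{Ja} Robert C. James,
{\it Nonreflexive spaces of type $2$},
Israel J. Math. 30 (1978), 1--13.

\bibitem[KS]{KS} Martin Kassabov and Mark Sapir,
{\it Nonlinearity of matrix groups},
J. Topol. Anal. 1 (2009), 251--260.

\bibitem[LS]{LS} Tim de Laat and Mikael de la Salle,
{\it Actions of higher rank groups on uniformly convex Banach spaces},
arXiv:2303.01405.

\bibitem[La1]{La1} Vincent Lafforgue,
{\it Un renforcement de la propri\'et\'e $(T)$},
Duke Math. J. 143 (2008), 559--602.

\bibitem[La2]{La2} Vincent Lafforgue,
{\it Propri\'et\'e $(T)$ renforc\'ee banachique et transformation de Fourier rapide},
J. Topol. Anal. 1 (2009), 191--206.

\bibitem[Li]{Li} Benben Liao,
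{\it Strong Banach property $(T)$ for simple algebraic groups of higher rank},
J. Topol. Anal. 6 (2014), 75--105.

\bibitem[LMR]{LMR} Alexander Lubotzky, Shahar Mozes and M. S. Raghunathan,
{\it The word and Riemannian metrics on lattices of semisimple groups},
Publ. Math. Inst. Hautes \'Etudes Sci. 91 (2000), 5--53.

\bibitem[Ma]{Ma} Bernard Maurey,
{\it Type, cotype and $K$-convexity},
Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1299--1332.

\bibitem[Mi1]{Mi1} Masato Mimura,
{\it Fixed point properties and second bounded cohomology of universal lattices on Banach spaces},
J. Reine Angew. Math. 653 (2011), 115--134.

\bibitem[Mi2]{Mi2} Masato Mimura,
{\it Strong algebraization of fixed point properties},
arXiv:1505.06728.

\bibitem[Ni]{Ni} Bogdan Nica,
{\it A true relative of Suslin's normality theorem},
arXiv:1412.2467.

\bibitem[Op1]{Op1} Izhar Oppenheim,
{\it Banach property $(T)$ for $\SL_n(\Z)$ and its applications},
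Invent. Math. 234 (2023), 893--930.

\bibitem[Op2]{Op2} Izhar Oppenheim,
{\it Banach fixed point property for Steinberg groups over commutative rings},
arXiv:2307.11064.

\bibitem[Sa1]{Sa1} Mikael de la Salle,
{\it Strong property $(T)$ for higher rank lattices},
Acta Math. 223 (2019), 151--193.

\bibitem[Sa2]{Sa2} Mikael de la Salle,
{\it A local characterization of Kazhdan projections and applications},
Comment. Math. Helv. 94 (2019), 623--660.

\bibitem[Sh]{Sh} Yehuda Shalom,
{\it The algebraization of Kazhdan's property $(T)$},
International Congress of Mathematicians, Vol. II, Eur. Math. Soc., 2006, 1283--1310.

\bibitem[Ya]{Ya} Jvbin Yao,
{\it Strong Banach property $(T)$ for $\SL_3(\mathbb R)$},
arXiv:2611.30842.

\end{thebibliography}
\end{document}
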